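\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\PSL}{\operatorname{PSL}}

\begin{document}

\title{Irreducible mixing representations of countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a countable group has an irreducible mixing representation exactly when one of its characters vanishes at infinity. Every ICC group has a continuum of them, with a dense set of coefficients in $\ell^p$ for all $p>2$.
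\end{abstract}

\section{Introduction}

Throughout, $\Gamma$ is a countably infinite group. A unitary representation of $\Gamma$ is {\em mixing} if its coefficients vanish at infinity, see \cite{BR88}. The regular representation is mixing, and Fig\`a-Talamanca \cite{FT77} used Riesz products to build mixing representations that are not contained in any of its multiples. It is less clear whether a mixing representation can be irreducible. An infinite center prevents this. Disintegration does not help either, since mixing need not pass to the components of a direct integral.

The classical examples are geometric. They include the principal series of free groups \cite{FP83}, boundary representations in negative curvature \cite{BM11}, and restrictions of representations of simple Lie groups to lattices \cite{HM79,CS91}. A natural general setting is that of ICC groups, those whose non-trivial conjugacy classes are infinite. These groups have faithful irreducible representations \cite{BH08}. To our knowledge it was not known whether they all have an irreducible mixing one.

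We prove that they do, and we give a necessary and sufficient condition for an arbitrary $\Gamma$. Like Fig\`a-Talamanca, we use Riesz products. The new point is that a long product of suitably chosen factors satisfies approximate Schur orthogonality relations. Relations of this kind are a known route to irreducibility for boundary representations \cite{BM11,BG19}. Here they come from a computation of second and third moments, and no geometry is involved.

A {\em state} on $\Gamma$ is a positive definite function $\phi$ with $\phi(e)=1$, which we extend linearly to $\C\Gamma$. It is {\em pure} if its GNS representation $\pi_\phi$ is irreducible, and $\pi_\phi$ is mixing if and only if $\phi\in c_0(\Gamma)$. A {\em character} is a conjugation invariant state $\tau$ such that $\pi_\tau(\Gamma)''$ is a factor. Given $\tau$, put
\[\phi_w(g)=\tau(w^*gw),\qquad \cN_\tau=\{\phi_w : w\in\C\Gamma,\ \tau(w^*w)=1\}.\]
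Our basic result is the following.

\begin{prop}\label{main}
Let $\tau\in c_0(\Gamma)$ be a character, and let $\cP$ be the closure of $\cN_\tau$ in $c_0(\Gamma)$.
\begin{enumerate}
\item The pure states are comeager in $\cP$.
\item There is a Cantor set of pure states in $\cP$ whose GNS representations are pairwise inequivalent.
\end{enumerate}
\end{prop}

\begin{cor}\label{criterion}
The following conditions are equivalent.
\begin{enumerate}
\item $\Gamma$ has an irreducible mixing representation.
\item $\Gamma$ has a factorial mixing representation.
\item $\Gamma$ has a character that vanishes at infinity.
\end{enumerate}
They hold whenever $\Gamma$ has only finitely many finite conjugacy classes.
\end{cor}

Both outcomes occur among groups with trivial center and finite conjugacy classes. On $\bigoplus_p\PSL_2(\mathbb F_p)$, the product of the normalized Steinberg characters vanishes at infinity, because the $p$-th one has modulus at most $1/p$ off the identity. On $\bigoplus_{\N}A_5$ no character vanishes at infinity, because a character restricts on each summand to one of five normalized irreducible characters, and none of these is $\delta_e$.

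For ICC groups we also control the rate of decay. Write $\ell^{2+}(\Gamma)=\bigcap_{p>2}\ell^p(\Gamma)$.

\begin{thm}\label{icc}
Let $\Gamma$ be an ICC group.
\begin{enumerate}
\item There is a continuum of pure states in $\ell^{2+}(\Gamma)$ whose GNS representations are pairwise inequivalent. The tensor product of any two of these representations is quasi-equivalent to the regular representation.
\item Let $\Phi:[0,1]\to[0,\infty)$ satisfy $\Phi(0)=0$ and $\Phi(t)=o(t^2)$ as $t\to0$. There is a pure state $\phi$ with $\sum_g\Phi(|\phi(g)|)<\infty$. It can be chosen so that $\pi_\phi$ is mixing and is the Koopman representation of a free non-singular action of $\Gamma$.
\end{enumerate}
\end{thm}

The exponent $2$ cannot be reached, for any ICC group. Indeed, an irreducible representation with a non-zero coefficient in $\ell^2(\Gamma)$ would be contained in the regular representation, which is of type II$_1$. The measure in (2) is only quasi-invariant, and we make no claim about probability measure preserving actions.

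\section{Preliminaries}

\subsection{A criterion for purity}

For a finite set $F\subset\Gamma$ and $\eps>0$, let $U(F,\eps)$ be the set of states $\phi$ for which there is $b=b^*\in\C\Gamma$ with
\[\phi(g^{-1}b^2g)<100\quad\text{and}\quad|\phi(g^{-1}bg')-\phi(g^{-1})\phi(g')|<\eps\qquad\text{for all }g,g'\in F.\]
This set is open for the topology of pointwise convergence on states.

\begin{lem}\label{pure}
A state that belongs to every $U(F,\eps)$ is pure.
\end{lem}
\begin{proof}
Let $\phi$ be such a state, with GNS representation $\pi$ and cyclic vector $\xi$. Take finite sets $F_n$ increasing to $\Gamma$, and let $b_n$ witness that $\phi\in U(F_n,1/n)$. For $g\in\Gamma$, the sequence $\pi(b_n)\pi(g)\xi$ is bounded by the first condition. By the second, it converges weakly to $\phi(g)\xi$. For $T\in\pi(\Gamma)'$ we have
\[\langle T\pi(b_n)\pi(g)\xi,\xi\rangle=\langle T\pi(g)\xi,\pi(b_n)\xi\rangle.\]
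In the limit, $\langle\pi(g)\xi,\xi\rangle\langle T\xi,\xi\rangle=\langle\pi(g)\xi,T^*\xi\rangle$ for all $g$, so $T^*\xi\in\C\xi$. Since $\xi$ is separating for $\pi(\Gamma)'$, the operator $T$ is scalar.
\end{proof}

\subsection{Averaging over conjugates}\label{averaging}

Fix a symmetric probability measure $\nu$ on $\Gamma$ with full support and $\nu(e)\geq1/2$. For a unitary representation $\sigma$, the operator $\sigma(\nu)$ is a positive contraction whose fixed vectors are the $\Gamma$-invariant ones. Hence $\sigma(\nu^{*n})$ converges strongly to the projection onto the invariant vectors. In particular, on a transitive $\Gamma$-set, $\nu^{*n}*\delta_y$ converges pointwise to the uniform measure if the set is finite, and to $0$ otherwise.

\begin{lem}\label{conj}
Let $\pi$ be a mixing representation and let $C$ be the conjugacy class of $g\in\Gamma$. Then $\int\pi(cgc^{-1})\,d\nu^{*n}(c)$ converges weakly to $|C|^{-1}\sum_{h\in C}\pi(h)$ if $C$ is finite, and to $0$ otherwise.
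\end{lem}
\begin{proof}
Apply the last observation to the $\Gamma$-set $C$. If $C$ is infinite, use that the coefficients of $\pi$ vanish at infinity.
\end{proof}

\subsection{Choosing the factors of a Riesz product}

\begin{lem}\label{generic}
If $\Gamma$ is ICC, there is a sequence $c_n\to\infty$ in $\Gamma$ such that $c_ngc_n$ and $c_n^{-1}gc_n^{-1}$ tend to infinity for all $g\in\Gamma$, while $c_ngc_n^{-1}$ and $c_n^{-1}gc_n$ tend to infinity for all $g\neq e$.
\end{lem}
\begin{proof}
It suffices to find, for each finite symmetric set $F\ni e$, an element $c$ with
\[cFc\cap F=\emptyset\qquad\text{and}\qquad cFc^{-1}\cap F=\{e\}.\]
Indeed, $c^{-1}$ then has the same properties, and $c^2\notin F$.

Take a finite set $B\subset\Gamma$ with $|B|>|F|^2$, and put $D=BFB^{-1}\cup FB^{-1}BF$. For $g\neq e$ and $h\in\Gamma$, the set of $u$ with $ugu^{-1}=h$ is empty or is a coset of a subgroup of infinite index. Finitely many such cosets cannot cover $\Gamma$, by Neumann's lemma \cite{Ne54}. So there is $u$ with $uDu^{-1}\cap D=\{e\}$.

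For every $d\in B$, the element $c=d^{-1}u$ satisfies $cFc^{-1}\cap F=\{e\}$. For $g,h\in F$, the equation $cgc=h$ reads $ugd^{-1}u=dh$. If it holds for both $d$ and $d'$, then
\[u(gd^{-1}d'g^{-1})u^{-1}=dd'^{-1},\]
which forces $d=d'$. So each pair $(g,h)$ excludes at most one $d\in B$, and some $d$ remains.
\end{proof}

For $z\in\{1,i\}$ and $c\in\Gamma$, put $a(z,c)=zc+\bar zc^{-1}\in\C\Gamma$.

\begin{lem}\label{increments}
Let $\tau$ be a character of $\Gamma$. There are finitely supported probability measures $\mu_n$ on $\{1,i\}\times\Gamma$, whose supports eventually avoid any given finite set, such that
\[\int\tau\big(y\,a(z,c)\,x\,a(z,c)\big)\,d\mu_n(z,c)\longrightarrow2\tau(y)\tau(x)\qquad\text{for all }x,y\in\C\Gamma.\]
If $\Gamma$ is ICC and $\tau=\delta_e$, we can take for $\mu_n$ a Dirac mass at a point $(1,c_n)$.
\end{lem}
\begin{proof}
With $a=a(z,c)$ we have
\[axa=cxc^{-1}+c^{-1}xc+z^2(cxc+c^{-1}xc^{-1}).\]
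So the last assertion follows from Lemma \ref{generic}.

In general, take $z$ uniform and independent of $c$, so that the last term averages to zero. As $M=\pi_\tau(\Gamma)''$ is a factor, the only vectors of $L^2(M,\tau)$ invariant under conjugation by $\Gamma$ are the scalars. By Section \ref{averaging}, the required convergence holds when $c$ has law $\nu^{*n}$. Since $\nu^{*n}\to0$ pointwise, there are finite sets $A_n$, eventually avoiding any given finite set, with $\nu^{*n}(A_n)\to1$. Conditioning $\nu^{*n}$ on $A_n$ does not change the limit.
\end{proof}

\section{Proof of the main results}

\subsection{General results}

Fix a character $\tau\in c_0(\Gamma)$ and put $M=\pi_\tau(\Gamma)''$. An infinite group has no non-zero finite dimensional mixing representation, so $M$ is a II$_1$ factor. We use the same letter for an element of $\C\Gamma$ and for its image in $M$, and we write $\|x\|_2=\tau(x^*x)^{1/2}$. For functions on $\Gamma$, $\|\cdot\|_\infty$ is the uniform norm.

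The next lemma is the main step. The fact that $C$ does not depend on $\delta$ will give the decay in Theorem \ref{icc}.

\begin{lem}\label{step}
Let $w_0\in\C\Gamma$ with $\|w_0\|_2=1$, let $F\subset\Gamma$ be finite and let $\eps>0$. There is $C>0$ such that, for every $\delta>0$, some $w\in\C\Gamma$ with $\|w\|_2=1$ satisfies
\[\phi_w\in U(F,\eps),\qquad\|\phi_w-\phi_{w_0}\|_\infty\leq\delta,\qquad\|ww^*\|_2\leq C.\]
If $\Gamma$ is ICC and $\tau=\delta_e$, we can take for $w$ a positive multiple of
\[w_0(1+rc_1)\cdots(1+rc_N),\qquad0<r<1,\quad c_1,\dots,c_N\in\Gamma,\]
and we can require each $c_k$ to avoid a prescribed finite set depending on $c_1,\dots,c_{k-1}$.
\end{lem}

\begin{proof}
We will construct random elements $w_1,\dots,w_N\in\C\Gamma$. For $k\geq0$ and $g\in F$, write
\[\phi_k=\phi_{w_k},\qquad h_k=w_k^*w_k,\qquad y_{g,k}=w_k^*(g-\phi_0(g))w_k,\qquad Y_k=\sum_{g\in F}\|y_{g,k}\|_2^2.\]
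Choose $\eta>0$ with $2\sqrt{3\eta}+3\eta<\eps/2$, and then $s>0$ so large that
\begin{equation}\label{s}
\tau(h_0^3)+3s\tau(h_0^2)<s^2\qquad\text{and}\qquad Y_0<\eta s.
\end{equation}
Let $N$ be a large integer and put $t=\sqrt{s/(2N)}$. We assume $t\leq1/12$, and we define $r\in(0,1)$ by $r/(1+r^2)=t$. Below, $o(1)$ refers to $N\to\infty$ with $s$ fixed, and is uniform in $k\leq N$.

\medskip
{\bf Step 1. The construction.}
Given $(z,c)$, put $a=a(z,c)$ and $v=(1+rzc)/\sqrt{1+r^2}$. Then $vv^*=1+ta$ and $\|a\|\leq2$. For $x,h\in M$ with $h\geq0$, the trace property gives
\begin{align*}
\tau(v^*xv)&=\tau(x)+t\tau(xa),\\
\|v^*xv\|_2^2&=\|x\|_2^2+t\tau\big((xx^*+x^*x)a\big)+t^2\tau(x^*axa),\\
\tau\big((v^*hv)^3\big)&=\tau(h^3)+3t\tau(h^3a)+3t^2\tau(h^2aha)+t^3\tau\big((ha)^3\big).
\end{align*}
By H\"older's inequality, $|\tau((ha)^3)|\leq8\tau(h^3)$. Since $\tau\in c_0(\Gamma)$, we also have $\tau(xa)\to0$ as $c\to\infty$, for each $x\in\C\Gamma$.

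Suppose that $w_0,\dots,w_k$ are known. We put $w_{k+1}=w_kv$, where $(z,c)$ is drawn from the measure $\mu_n$ of Lemma \ref{increments}, with $n$ depending on the previous outcomes. Let $\E_k$ denote the expectation over this draw. By the above formulas, we can take $n$ so large that
\begin{align}
\Big|\E_k\|v^*xv\|_2^2-\|x\|_2^2-\frac sN|\tau(x)|^2\Big|&\leq N^{-2}\quad\text{for }x\in\{h_k\}\cup\{y_{g,k}:g\in F\},\label{second}\\
\E_k\tau(h_{k+1}^3)&\leq(1+8t^3)\tau(h_k^3)+\frac{3s}N\tau(h_k)\tau(h_k^2)+N^{-2}.\label{third}
\end{align}
The set $D_k=\{g\in\Gamma:|\phi_k(g)-\phi_0(g)|>t\}$ is finite, and
\begin{equation}\label{difference}
\phi_{k+1}(g)-\phi_k(g)=t\tau(w_k^*gw_ka).
\end{equation}
So we can also require that $|\phi_{k+1}-\phi_k|\leq t/N$ on $D_k$, for every outcome of the draw. The whole process has finitely many outcomes.

\medskip
{\bf Step 2. The uniform estimate.}
We claim that, for every outcome and every $k\leq N$,
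\begin{equation}\label{uniform}
\|\phi_k-\phi_0\|_\infty\leq5t+kt/N\leq6t.
\end{equation}
Assume this for some $k<N$. On $D_k$, the bound for $k+1$ follows from our last requirement. Since $\|w_k\|_2^2=\phi_k(e)\leq2$, formula \eqref{difference} gives $\|\phi_{k+1}-\phi_k\|_\infty\leq4t$. So $|\phi_{k+1}-\phi_0|\leq5t$ outside $D_k$, and the claim follows by induction. In particular,
\begin{equation}\label{first}
|\tau(h_k)-1|\leq6t\qquad\text{and}\qquad|\tau(y_{g,k})|=|\phi_k(g)-\phi_0(g)\phi_k(e)|\leq12t.
\end{equation}

\medskip
{\bf Step 3. The moments.}
Summing \eqref{second} and using \eqref{first}, we obtain
\[\E\,\tau(h_k^2)=\tau(h_0^2)+sk/N+o(1),\qquad\E\,Y_N=Y_0+o(1).\]
As $Nt^3\to0$, we have $(1+8t^3)^N\to1$. So \eqref{third} gives
\[\E\,\tau(h_N^3)\leq\tau(h_0^3)+3s\big(\tau(h_0^2)+s\big)+o(1).\]
By \eqref{s}, for large $N$ we have $\E\,\tau(h_N^2)\geq s$, $\E\,\tau(h_N^3)\leq4s^2$ and $\E\,Y_N\leq\eta s$. Therefore some outcome satisfies
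\[\frac s3+\frac{\tau(h_N^3)}{12s}+\frac{Y_N}{3\eta}\leq\tau(h_N^2).\]
Fix such an outcome, and put $L=\tau(h_N^2)$ and $m=\tau(h_N)\in[1/2,2]$. The three terms on the left are non-negative, so
\begin{equation}\label{outcome}
\tau(h_N^3)\leq12sL\leq36L^2\qquad\text{and}\qquad Y_N\leq3\eta L.
\end{equation}
By Cauchy--Schwarz, $L^2\leq m\tau(h_N^3)\leq24sL$. Hence $L\leq24s$.

\medskip
{\bf Step 4. Schur orthogonality.}
Put $w=m^{-1/2}w_N$, $\rho=w_Nw_N^*$ and $b=m\rho/L$. Note that $\rho$ and $h_N$ have the same moments. We have $\|ww^*\|_2^2=L/m^2\leq96s$, so we set $C=\sqrt{96s}$. By \eqref{uniform} and \eqref{first}, $\|\phi_w-\phi_0\|_\infty\leq12t$.

For $g\in F$, H\"older's inequality and \eqref{outcome} give
\[\phi_w(g^{-1}b^2g)=\frac m{L^2}\tau(g\rho g^{-1}\rho^2)\leq\frac m{L^2}\tau(\rho^3)\leq72.\]
For $g,g'\in F$ we have, in $L^2(M,\tau)$,
\[\phi_w(g^{-1}bg')=\frac1L\langle w_N^*g'w_N,w_N^*gw_N\rangle=\frac1L\big\langle\phi_0(g')h_N+y_{g',N},\ \phi_0(g)h_N+y_{g,N}\big\rangle.\]
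Since $\|h_N\|_2^2=L$, it follows from \eqref{outcome} that
\[|\phi_w(g^{-1}bg')-\phi_0(g^{-1})\phi_0(g')|\leq2\sqrt{3\eta}+3\eta<\eps/2.\]
Replacing $\phi_0$ by $\phi_w$ in this inequality costs at most $24t$. So $w$ has the required properties once $N$ is large enough that $12t\leq\delta$ and $24t\leq\eps/2$.

For the last assertion, use the Dirac masses of Lemma \ref{increments}. Any finite set can be avoided by increasing $n$ in Step 1.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
(1) The space $\cP$ is Polish and consists of states. By Lemma \ref{step}, the open set $U(F,\eps)\cap\cP$ is dense in $\cP$. We conclude with Lemma \ref{pure}, since only countably many pairs $(F,\eps)$ are needed.

(2) For $x$ in the countable ring $\Q(i)\Gamma$, put
\[R_x=\{(\phi,\psi)\in\cP\times\cP:\|\phi(x^*\,\cdot\,x)-\psi\|\leq1/2\},\]
where the norm is that of the dual of $C^*(\Gamma)$. This norm is lower semicontinuous for pointwise convergence, so $R_x$ is closed.

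Suppose that $\phi$ is pure and $\psi\in\cN_\tau$. Then $\pi_\phi$ and $\pi_\psi$ are disjoint, being of types I and II. So the positive functionals $\phi(x^*\,\cdot\,x)$ and $\psi$ have orthogonal supports, and $(\phi,\psi)\notin R_x$. Such pairs are dense by (1), so $R_x$ is nowhere dense.

If $\pi_\phi$ and $\pi_\psi$ are equivalent, then $\psi$ is a vector state of $\pi_\phi$, and $(\phi,\psi)$ lies in some $R_x$. Thus unitary equivalence is a meager relation on $\cP$. By Mycielski's theorem \cite[Theorem 19.1]{Ke95}, a meager equivalence relation on a non-empty Polish space admits a Cantor set of pairwise inequivalent points inside any comeager subset. We apply this to the set of pure states.
\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
Clearly (1) implies (2), and (3) implies (1) by Proposition \ref{main}.

Assume (2), and let $\phi$ be a vector state of a factorial mixing representation $\pi$. If the conjugacy class of $g$ is finite, its average $z_g$ is central in $\C\Gamma$, so $\pi(z_g)$ is a scalar $\chi(g)$. If the class is infinite, put $\chi(g)=0$. By Lemma \ref{conj},
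\begin{equation}\label{limit}
\chi(g)=\lim_n\int\phi(cgc^{-1})\,d\nu^{*n}(c)\qquad\text{for all }g\in\Gamma.
\end{equation}
So $\chi$ is a state, and it is conjugation invariant by definition. For $\eps>0$, the set $\{|\chi|>\eps\}$ is contained in the union of those finite conjugacy classes that meet the finite set $\{|\phi|>\eps\}$. Hence $\chi\in c_0(\Gamma)$.

It remains to check that $\pi_\chi(\Gamma)''$ is a factor. By \eqref{limit}, $\pi_\chi$ is weakly contained in $\pi$. So $\pi_\chi(z_g)=\chi(g)1$ when the class of $g$ is finite. Lemma \ref{conj}, applied to $\pi_\chi$, now shows that $\int\pi_\chi(cgc^{-1})\,d\nu^{*n}(c)\to\chi(g)1$ weakly, for every $g$. We still write $\chi$ for the faithful normal trace that it defines on $\pi_\chi(\Gamma)''$. For a central element $x$,
\[\chi(x\pi_\chi(g))=\int\chi\big(x\pi_\chi(cgc^{-1})\big)\,d\nu^{*n}(c)\longrightarrow\chi(x)\chi(g).\]
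Thus $x=\chi(x)1$, and (3) holds.

Finally, the center of the group von Neumann algebra is generated by the sums over the finite conjugacy classes. If there are finitely many of these classes, the center is finite dimensional. The regular representation then has a factorial subrepresentation, which is mixing.
\end{proof}

\subsection{The case of ICC groups}

Let $\Gamma$ be ICC and take $\tau=\delta_e$. Then $\phi_w(g)$ is the coefficient of $g^{-1}$ in $ww^*$, so
\begin{equation}\label{plancherel}
\|\phi_w\|_{\ell^2}=\|ww^*\|_2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{icc}]
(1) The norms of $\ell^p$, $p>2$, make $\ell^{2+}(\Gamma)$ a separable Fr\'echet space. Let $\cP'$ be the closure of $\cN_\tau$ in this space. In Lemma \ref{step}, formula \eqref{plancherel} gives
\[\|\phi_w-\phi_{w_0}\|_{\ell^p}^p\leq\delta^{p-2}\big(C+\|\phi_{w_0}\|_{\ell^2}\big)^2\qquad\text{for all }p>2,\]
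and this tends to $0$ with $\delta$. So each $U(F,\eps)\cap\cP'$ is open and dense in $\cP'$. The proof of Proposition \ref{main} now applies to $\cP'$ without change, and gives the desired continuum of pure states.

Let $\phi,\psi\in\cP'$, with GNS vectors $\xi,\zeta$. The vectors $\pi_\phi(g)\xi\ot\pi_\psi(h)\zeta$ are total for $\pi_\phi\ot\pi_\psi$. The diagonal coefficient of each is a product of two functions in $\ell^4(\Gamma)$, so it is in $\ell^2(\Gamma)$. By Godement's theorem \cite[13.8.6]{Di77}, a square summable positive definite function is a diagonal coefficient of the regular representation. So $\pi_\phi\ot\pi_\psi$ is contained in a multiple of the regular representation. As the latter is factorial, the two are quasi-equivalent.

\medskip
(2) Starting from $w_0=1$, we apply the last assertion of Lemma \ref{step} repeatedly. Numbering all the factors consecutively, we obtain elements
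\[w_k=\frac{1+r_1c_1}{\sqrt{1+r_1^2}}\cdots\frac{1+r_kc_k}{\sqrt{1+r_k^2}},\qquad0<r_i<1,\quad c_i\in\Gamma.\]
We first specify which finite sets the $c_i$ must avoid, and then the parameters of each application.

Let $\Omega=\prod_{i\geq1}\{0,1\}$, with the product probability measure $\mu$ for which the $i$-th coordinate equals $1$ with probability $r_i^2/(1+r_i^2)$. For $u\in\{0,1\}^k$, let $[u]\subset\Omega$ be the corresponding cylinder, and put $p(u)=c_1^{u_1}\cdots c_k^{u_k}$. Then
\[w_k=\sum_{u\in\{0,1\}^k}\mu([u])^{1/2}\,p(u).\]
Enumerate $\Gamma=\{g_1,g_2,\dots\}$ and put
\[W_k=p(\{0,1\}^k),\qquad E_k=W_kW_k^{-1}\cup\{g_1^{\pm1},\dots,g_k^{\pm1}\},\]
with $W_0=E_0=\{e\}$. We require that $c_{k+1}\notin W_k^{-1}E_kW_k$ for all $k\geq0$. For $g\in E_k$, words $u,u'$ of length $k$, and words $v,v'$ of equal length, this implies
\begin{equation}\label{dissociate}
g\,p(uv)=p(u'v')\quad\Longleftrightarrow\quad g\,p(u)=p(u')\ \text{ and }\ v=v'.
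\end{equation}
Indeed, if the left equality holds, our requirement forces $v$ and $v'$ to have the same last letter. We cancel this letter and continue. Taking $k=0$, we see that $p$ is injective on words of a given length, so $\|w_k\|_2=1$ for all $k$. It also follows from \eqref{dissociate} that $\phi_{w_l}=\phi_{w_k}$ on $E_k$ for all $l\geq k$. So the states $\phi_{w_k}$ converge pointwise to a state $\phi$, which agrees with $\phi_{w_k}$ on $E_k$. Note that $E_k$ contains the support of $\phi_{w_k}$.

In the $j$-th application of Lemma \ref{step} we take $F_j=\{g_1,\dots,g_j\}$ and $\eps=1/j$. Let $C_j$ be the constant that we get, $\delta_j$ the value that we choose for $\delta$, and $\psi_j\in U(F_j,1/j)$ the resulting state, with $\psi_0=\delta_e$. By openness there is $\gamma_j>0$ such that every state within uniform distance $\gamma_j$ of $\psi_j$ lies in $U(F_j,1/j)$. Since $C_j$ is known before $\delta_j$ is chosen, we can arrange that
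\[\delta_j\leq2^{-j}\min(1,\gamma_1,\dots,\gamma_{j-1})\qquad\text{and}\qquad\Phi(t)\leq2^{-j}C_j^{-2}t^2\ \text{ for }0\leq t\leq\delta_j.\]
Then $\psi_j\to\phi$ uniformly, so $\pi_\phi$ is mixing. Moreover $\phi\in U(F_j,1/j)$ for all $j$, so $\phi$ is pure by Lemma \ref{pure}. If $\psi_j(g)\neq0=\psi_{j-1}(g)$, then $|\phi(g)|=|\psi_j(g)|\leq\delta_j$. Hence, by \eqref{plancherel},
\[\sum_{g\in\Gamma}\Phi(|\phi(g)|)\leq\Phi(1)+\sum_{j\geq1}2^{-j}C_j^{-2}\|\psi_j\|_{\ell^2}^2\leq\Phi(1)+1.\]

It remains to construct the action. We use a non-singular version of the $(C,F)$-construction surveyed in \cite{Da08}. Let $X$ be the set of sequences $(g\,p(\omega_1\cdots\omega_k))_{k\geq1}$, for $g\in\Gamma$ and $\omega\in\Omega$, modulo eventual equality. The group $\Gamma$ acts freely on $X$ by left multiplication. By \eqref{dissociate}, taking $g=e$ identifies $\Omega$ with a subset of $X$, whose translates cover $X$.

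Let $g\in E_k$ and $u,u'\in\{0,1\}^k$. By \eqref{dissociate} again, $g[u]$ meets $[u']$ only if $g\,p(u)=p(u')$. In that case $g$ maps $[u]$ onto $[u']$ by changing the prefix, which multiplies $\mu$ by a constant. So $X$ has a standard Borel structure and a quasi-invariant $\sigma$-finite measure that restrict to the given ones on $\Omega$.

Let $\kappa$ be the Koopman representation on $L^2(X)$, and put $\xi_u=\mu([u])^{-1/2}1_{[u]}$. For $g,u,u'$ as above, $\kappa(g)\xi_u$ equals $\xi_{u'}$ if $g\,p(u)=p(u')$, and is orthogonal to $\xi_{u'}$ otherwise. Since $1_\Omega=\sum_u\mu([u])^{1/2}\xi_u$, we get
\[\langle\kappa(g)1_\Omega,1_\Omega\rangle=\phi_{w_k}(g)=\phi(g)\qquad\text{for }g\in E_k.\]
Writing $0^k$ for the zero word, we also get $\xi_u=\kappa(p(u))\xi_{0^k}$ and $1_\Omega=\kappa(w_k)\xi_{0^k}$. As $r_i<1$, the element $w_k$ is invertible in $\ell^1(\Gamma)$. So the cyclic subspace of $1_\Omega$ contains $\xi_{0^k}$, hence every $\xi_u$. It therefore contains $L^2(\Omega)$ and its translates, and it is all of $L^2(X)$. Thus $\kappa$ is equivalent to $\pi_\phi$.
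\end{proof}

\end{document}
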